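```latex
\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Non-differentiable geodesics in Carnot groups]
{Transition layers and non-differentiable geodesics in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a length minimizing curve in a Carnot group of rank two that has
neither a left nor a right derivative at an interior point. Hence
sub-Riemannian geodesics need not be of class $C^1$, even for real-analytic,
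left-invariant structures. Their tangents need not be unique, and need not be
lines.

The curve is given by an explicit cubic differential equation. It consists of
infinitely many transition layers, nested around one point. Its minimality
follows from a general criterion, which shows that certain curves that are
almost minimizing at small scales become exactly minimizing when they are lifted
to a group of sufficiently large step.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

Much of the calculus of variations on a sub-Riemannian manifold depends on the
Carnot-Carath\'eodory distance and on the curves that realize it. An example is
the work of Cinti, Franchi and Gonz\'alez \cite{CFG}, where the perimeter of a
contact manifold is obtained as a $\Gamma$-limit of phase transition energies.
Their recovery sequences require the Eikonal equation, which they derive in
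\cite[Section 3.2]{CFG} from the initial velocity of a length minimizing curve.
That velocity exists because minimizers in contact manifolds are smooth.

Whether minimizers in a general sub-Riemannian manifold are of class $C^1$, or
at least have a velocity at every point, is the basic form of the regularity
problem for geodesics; see \cite[Chapter 10]{Mo2}, \cite{Ag} and \cite{Monti}.
In this paper we show that the answer is negative, already in Carnot groups. The
building block of the counterexample is the optimal profile of a one-dimensional
phase transition.

We first describe the setting. Let $\F_N$ be the free Carnot group of rank $2$
and step $N$, with the sub-Riemannian metric for which its two generators are
orthonormal. Every Lipschitz curve in the Euclidean plane has a horizontal lift
to $\F_N$. The lift has the same length and is unique up to left translations.
If $\delta_r$ are the dilations of $\F_N$, a \emph{blow-up} at $0$ of a curve
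$\gamma$ is a locally uniform limit of
$s\mapsto\delta_{1/r}(\gamma(0)^{-1}\gamma(rs))$ along a sequence
$r\downarrow0$.

Let $(p(\tau),q(\tau))$, $\tau\ge0$, be the solution of
\begin{equation}\label{system}
\dot p=\tfrac12\,p(1-p^2)+\tfrac14\,(9-p^2)(q-p),\qquad \dot q=2(q-p),
\end{equation}
with $p(0)=q(0)=\frac12$. We shall see that it is global and bounded. Set
\begin{equation}\label{curve}
f_\eps(t):=\eps\,t\,p(-\log|t|)\quad\text{for }0<|t|\le1,\qquad f_\eps(0):=0.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $\eps>0$ be small enough. Then $f_\eps$ is Lipschitz continuous, and there
exists $N_0$ with the following property. For $N\ge N_0$, let $\gamma$ be the
lift to $\F_N$ of the graph of $f_\eps$, parametrized by arclength, with
$\gamma(0)$ lying above the origin. Then:
\begin{itemize}
\item[\emph{i)}] Minimality: $\gamma$ is the unique shortest horizontal curve
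between its endpoints.
\item[\emph{ii)}] Non-differentiability: we have
\[
\liminf_{t\to0^\pm}\frac{f_\eps(t)}t=-\eps,\qquad
\limsup_{t\to0^\pm}\frac{f_\eps(t)}t=\eps .
\]
In particular $\gamma$ has neither a left nor a right derivative at $0$.
\item[\emph{iii)}] Tangents: the blow-ups of $\gamma$ at $0$ include two
distinct lines and a curve that is not a line.
\end{itemize}
\end{theorem}

A free Carnot group of higher rank contains $\F_N$ and projects onto it without
increasing lengths, so the example exists in every rank. We do not estimate the
step $N_0$. The same method produces every H\"older exponent for the velocity.

\begin{theorem}\label{holder}
Let $\mu\in(0,1)$. For $N$ large enough, the graphs over $[-1,1]$ of
$\frac15|t|^{1+\mu}$ and of $\frac15\max\{t,0\}^{1+\mu}$ lift to length
minimizing curves in $\F_N$.
\end{theorem}

Let us recall what was known. Normal minimizers are smooth, so the problem
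concerns strictly abnormal ones. These were discovered by Montgomery \cite{Mo1},
and studied in rank two by Liu and Sussmann \cite{LS}. After the work of
Leonardi and Monti \cite{LM}, Hakavuori and Le Donne \cite{HL1} proved that
minimizers have no corners. Monti, Pigati and Vittone \cite{MPV} showed that at
each point at least one blow-up is a line. By \cite{HL2}, every blow-up remains
minimizing when the step is lowered by one. Theorem \ref{main} shows that these
results cannot be improved to uniqueness, or to linearity, of all blow-ups.

Minimizers are known to be $C^1$ in several classes: rank two and step at most
four \cite{BCJPS}, three-dimensional analytic manifolds \cite{BFPR}, and
metabelian distributions of rank two \cite{LPS}. In the opposite direction,
Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo \cite{CJ}
found the first non-smooth minimizer, which is $C^2$ but not $C^3$ at an
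endpoint. Interior singularities, branching, and non-smooth examples in Carnot
groups are treated in \cite{RSS}. These two papers are the closest to ours. To
our knowledge, all previously known minimizers are of class $C^1$.

We now give an overview of the proof and of the ideas that it borrows. In Section
\ref{sec2} we pass to the plane, where the task is to minimize length among
paths $(t,x)$ with prescribed iterated integrals. To a competitor we attach its
\emph{defect} $b$, which is the time during which it fails to move forward in the
$t$ direction. If a Lipschitz function $Y$ vanishes at the initial point and
$\int Y^2\,dt=0$, then $Y=O(b)$. This is a version of the argument of \cite{LS}.
We apply it to iterated integrals that vanish along the reference curve because
of its differential equation. Polynomial differential equations were used by
Hakavuori \cite{H} to produce abnormal curves in Carnot groups.

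Section \ref{sec3} treats the model case. The function
\begin{equation}\label{sigma}
\sigma(t):=\frac t{\sqrt{1+t^2}}
\end{equation}
is the optimal profile, in the sense of Modica and Mortola \cite{MM}, of the
double well potential $|1-\xi^2|^3$. We show that the graph of a small multiple
of $\sigma$ lifts to a minimizer in $\F_{17}$, with a lower bound for competitors
that is uniform in the length of the interval. For other minimizing curves of
heteroclinic type, see \cite{BM}.

Section \ref{sec4} contains the main new step. The equation of $f_\eps$
degenerates at $t=0$, so the bound $Y=O(b)$ loses a large power of $|t|$ when it
is translated into a bound on the competitor. We show that this loss can be made
an arbitrarily small power of $b$ by raising the step. Consequently a competitor
passes within distance $o(b)$ of the reference curve at two points with
$|t|\approx b^{1-\alpha}$, where $\alpha>0$ is as small as we like. Between these
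points the reference curve can be replaced by a single layer. The replacement of
a path by a short one with the same iterated integrals, which we use here, is a
standard device of rough path theory \cite[Chapter 10]{FV}.

In Section \ref{sec5} we study the system \eqref{system} and conclude. The system
has an attracting cycle formed by two saddles and two connections, as in Bowen's
example of an orbit without time averages \cite{Ta}. It is designed so that the
saddles correspond to two lines and the connections to two layers.

\section{Reduction to a planar problem}\label{sec2}

\subsection{Geometric setting}

A \emph{path} is a Lipschitz map $\Gamma=(h_0,h_1):[0,\ell]\to\R^2$. We write
$t=h_0$, and usually $x=h_1$. An integral $\int Y\,dt$ along $\Gamma$ means
$\int Y(s)\dot t(s)\,ds$. Concatenation of paths is denoted by $*$.

For a word $w=w_1\dots w_j$ in the letters $0,1$, of length $|w|=j$, the iterated
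integral $S_w$ is defined by
\[
S_\emptyset=1,\qquad S_{wa}(s)=\int_0^sS_w\,dh_a\quad(a=0,1).
\]
The series $S=\sum_wS_wX_{w_1}\cdots X_{w_j}$ in two non-commuting variables
solves $dS=S\,(X_0\,dh_0+X_1\,dh_1)$. Its final value is the \emph{signature} of
$\Gamma$. We write $\Gamma\sim_N\Gamma'$ if the signatures of $\Gamma$ and
$\Gamma'$ agree on all words of length at most $N$. We use three classical facts,
for which we refer to \cite[Chapter 7]{FV}.
\begin{itemize}
\item[(F1)] The signature is multiplicative under concatenation, and is inverted
when the path is reversed. The signatures truncated at order $N$ form the group
$\F_N$, and the truncation of $s\mapsto S(s)$ is the horizontal lift of $\G\Gamma$.
\item[(F2)] Each $g\in\F_N$ is the truncated signature of a path of length at
most $C_N\max_{1\le|w|\le N}|g_w|^{1/|w|}$.
\item[(F3)] A product $S_wS_{w'}$ is a linear combination, with universal
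coefficients, of the $S_{w''}$ with $|w''|=|w|+|w'|$.
\end{itemize}
By (F1), the lift of a path $\bar\Gamma$ is minimizing in $\F_N$ exactly when
$\Len(\Gamma)\ge\Len(\bar\Gamma)$ for all $\Gamma\sim_N\bar\Gamma$.

Consider the paths issuing from a fixed point. An \emph{observable} of degree at
most $N$ is a linear combination, with constant coefficients, of the $S_w$ with
$|w|\le N$. It assigns a function of $s$ to each path. The coordinates $t,x$ are
observables. By (F3), sums, products, and indefinite integrals in $dt$ or $dx$ of
observables are observables. If $\Gamma\sim_N\bar\Gamma$, every observable of
degree at most $N$ has the same final value on the two paths.

\begin{lemma}\label{taylor}
Let $V_0,V_1$ be smooth vector fields on an open set $U\subset\R^d$, bounded
together with their derivatives up to order $J$. Consider the solutions of
$dZ=V_0(Z)\,dh_0+V_1(Z)\,dh_1$, with the same initial value, driven by two paths
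$\Gamma\sim_J\Gamma'$ of length at most $\lambda$. If both stay in $U$, their
final values differ by at most $C\lambda^{J+1}$, where $C$ depends only on $J$,
$d$ and the bounds on $V_0,V_1$.
\end{lemma}

\begin{proof}
Apply $J+1$ times the identity
$\phi(Z(s))=\phi(Z(0))+\sum_a\int_0^s(V_a\phi)(Z)\,dh_a$, starting from a
coordinate function $\phi$. The result is a combination of the $S_w$ with
$|w|\le J$, whose coefficients depend only on $Z(0)$, plus $(J+1)$-fold integrals
of bounded functions.
\end{proof}

Suppose that $t(0)=-1$ and that $\varphi$ is smooth near the range of $t$. Let
$\bar S(t)$ be the signature of the graph of $\varphi$, run from $-1$ to $t$. The
\emph{signature of $\Gamma$ relative to $\varphi$} is
$R(s):=\bar S(t(s))^{-1}S(s)$. We have $R_\emptyset=1$, $R_0=0$, and
differentiation gives
\begin{equation}\label{relative}
dR_{w_1\dots w_j}=R_{w_1\dots w_{j-1}}\,dh_{w_j}
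-c_{w_1}(t)\,R_{w_2\dots w_j}\,dt,\qquad c_0=1,\quad c_1=\varphi'.
\end{equation}

\subsection{The defect of a path}

If $\Gamma=(t,x)$ is parametrized by arclength, its \emph{defect} is
\[
b(\Gamma):=\big|\{s\in[0,\ell]:\ \dot t(s)<\tfrac12\}\big|.
\]
It is additive under concatenation. For $m\in\R$ we put
$L(m):=\sqrt{1+m^2}$ and $\e(m):=(1,m)/L(m)$, so that
\begin{equation}\label{form}
\e(m)\cdot d\Gamma=L(m)\,dt+L'(m)\,(dx-m\,dt).
\end{equation}

\begin{lemma}\label{defect}
Let $\Gamma$ be parametrized by arclength, and let $b=b(\Gamma)$.
\begin{itemize}
\item[\emph{i)}] If $s_1\le s_2$, then
$t(s_2)-t(s_1)\ge\frac12(s_2-s_1)-\frac32b$.
\item[\emph{ii)}] If $\phi\ge0$ is continuous on a compact subinterval of
$[0,\ell]$, then on that interval $\int\phi\,ds\le2\int\phi\,dt+3b\max\phi$.
\item[\emph{iii)}] If $Y$ is $\Lambda$-Lipschitz on $[0,\ell]$, $Y(0)=0$ and
$\int Y^2\,dt=0$, then
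\[
\max|Y|\le9\Lambda b,\qquad\int Y^2\,ds\le243\,\Lambda^2b^3.
\]
\item[\emph{iv)}] If $m:[0,\ell]\to[-\frac12,\frac12]$ is measurable, then
$\Len(\Gamma)\ge\int\e(m)\cdot d\Gamma+b/8$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B=\{\dot t<\frac12\}$. Since $\dot t\ge-1$, we have
$1\le2\dot t+3\chi_B$. This gives i) and ii).

In iii), set $M=\max|Y|$. The function $|Y|$ needs time at least $M/\Lambda$ to
rise from $0$ to $M$. The Lipschitz bound and ii) then give
\[
\frac{M^3}{3\Lambda}\le\int Y^2\,ds\le3bM^2,
\]
and both estimates follow.

Finally, on $B$ the angle between $\dot\Gamma$ and $\e(m)$ is at least
$\frac\pi3-\arctan\frac12>\frac\pi6$, and $1-\cos\frac\pi6>\frac18$. This proves
iv).
\end{proof}

\subsection{A minimality criterion}

\begin{definition}
A Lipschitz function $\varphi:\R\to\R$ is \emph{stable of order $n$} if
\[
\Len(\Gamma)\ge\Len(\bar\Gamma)+\tfrac1{16}\,b(\Gamma)
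\]
whenever $\bar\Gamma$ is the graph of $\varphi$ over a compact interval and
$\Gamma\sim_n\bar\Gamma$.
\end{definition}

Stability is preserved by the rescaling $\varphi\mapsto\rho\,\varphi(\cdot/\rho)$,
$\rho>0$. By Lemma \ref{defect} iv), a linear function with slope in
$[-\frac12,\frac12]$ is stable of order $1$.

Let $f:[-1,1]\to\R$ have Lipschitz constant less than $\frac12$, let $f(0)=0$,
and set $F(t):=\int_0^tf$. We consider two hypotheses.
\begin{itemize}
\item[\emph{H1.}] There is a polynomial $\Psi$ in two variables such that
\[
f'(t)=\Psi\Big(\frac{f(t)}t,\frac{2F(t)}{t^2}\Big)\qquad\text{for }t\ne0.
\]
\item[\emph{H2.}] There are $n\ge1$ and $\mu,C>0$ such that, for every
$T\in(0,1]$, some function $\varphi_T$ that is stable of order $n$ satisfies
\[
\int_{-T}^T|f'-\varphi_T'|\,dt\le CT^{1+\mu}.
\]
\end{itemize}

\begin{theorem}\label{criterion}
Assume H1 and H2. Then, for all $N$ large enough, the lift to $\F_N$ of the graph
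of $f$ is the unique shortest horizontal curve between its endpoints.
\end{theorem}

This is proved in Section \ref{sec4}. Before that, we construct the stable
functions to which it will be applied.

\section{A lower bound inequality for transition layers}\label{sec3}

\begin{theorem}\label{layer}
There is $\eps_0>0$ such that $\varphi(t)=mt+a\sigma(t)$ is stable of order $17$
whenever $|m|,|a|\le\eps_0$.
\end{theorem}

\begin{proof}
We may assume $a\ne0$. Let $\bar\Gamma$ be the graph of $\varphi$ over
$[t_-,t_+]$. Let $\Gamma\sim_{17}\bar\Gamma$ be parametrized by arclength on
$[0,\ell]$, with the same initial point, and put $b=b(\Gamma)$. We may suppose
that
\begin{equation}\label{short}
\Len(\Gamma)\le\Len(\bar\Gamma)+b/16.
\end{equation}
All constants in this proof are absolute, and $\|\cdot\|_2$ is the norm of
$L^2([0,\ell],ds)$.

Define the observables
\begin{align*}
\xi&:=\frac{x-mt}a,&\eta&:=(1+t_-^2)^{-1/2}-\int\xi(1-\xi^2)\,dt,\\
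Y&:=\xi^2+\eta^2-1,&v&:=\int\big(d\xi-\eta(1-\xi^2)\,dt\big),
\end{align*}
where the integrals start at the initial point. Their degrees are at most $1$,
$4$, $8$ and $7$. Along $\bar\Gamma$ we have $\xi=\sigma(t)$,
$\eta=(1+t^2)^{-1/2}$ and $Y=v=0$. Hence, along $\Gamma$, the functions $Y$ and
$v$ vanish at both endpoints, and
\begin{equation}\label{constraints}
\int Y^2\,dt=\int v^2\,dt=0,\qquad\int(1-\xi^2)^2\,dt\le\frac\pi2.
\end{equation}

\emph{Step 1: Energy bounds.} The integral of the constant form
$\e(m)\cdot d\Gamma$ is the same on both paths. By \eqref{form} and $L''\le1$, it
is at least $\Len(\bar\Gamma)-\frac{a^2}2\int_\R(\sigma')^2$. Therefore Lemma
\ref{defect} iv) and \eqref{short} give
\[
\frac b8\le\Len(\Gamma)-\int\e(m)\cdot d\Gamma
=\frac12\|\dot\Gamma-\e(m)\|_2^2\le Ca^2+\frac b{16}.
\]
Since $a\dot\xi=(-m,1)\cdot(\dot\Gamma-\e(m))$, we obtain
\begin{equation}\label{energy}
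b\le Ca^2,\qquad\|\dot\xi\|_2\le C.
\end{equation}
Let $M=\max|\xi|$, and recall that $|\xi(0)|<1$. If $M\ge2$, the Modica--Mortola
argument, together with Lemma \ref{defect} ii) and \eqref{constraints}, yields
\[
\int_1^M(r^2-1)\,dr\le\|1-\xi^2\|_2\,\|\dot\xi\|_2
\le C(\pi+3bM^4)^{1/2}\le CM^2.
\]
Thus $M\le C$ in any case. It follows that $\|1-\xi^2\|_2\le C$, and then
$|\dot\eta|\le C$ and $\|\dot\eta\|_2\le C$.

\emph{Step 2: Bounds for $Y$ and $v$.} We have
$|\dot Y|\le C(|a|^{-1}+\max|\eta|)$. By Lemma \ref{defect} iii) and
\eqref{energy},
\[
\max\eta^2-1\le\max|Y|\le C|a|+Ca^2\max|\eta|.
\]
Hence $|\eta|\le C$, and both $Y$ and $v$ are $C/|a|$-Lipschitz. The same lemma
now gives
\begin{equation}\label{Yv}
\max|Y|\le C|a|,\qquad\|Y\|_2+\|v\|_2\le\frac{Cb^{3/2}}{|a|}\le Cb.
\end{equation}
If $\eps_0$ is small, $\zeta:=(\xi,\eta)$ stays in the annulus
$\mathcal A=\{\frac12\le|\zeta|^2\le\frac32\}$.

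\emph{Step 3: Line integrals.} Write
$\zeta=r(\sin\vartheta,\cos\vartheta)$, with $\vartheta$ continuous and
$\vartheta(0)=\arctan t_-$. Then $|r-1|\le|Y|$ and
$\|\dot\zeta\|_2+\|\dot\vartheta\|_2\le C$. From
$r^2d\vartheta=\eta\,d\xi-\xi\,d\eta$ we find
\[
(1-\xi^2)\,dt=d\vartheta-\eta r^{-2}\,dv.
\]
Let $G\in C^1(\mathcal A)$ and $g(\vartheta):=G(\sin\vartheta,\cos\vartheta)$. We
claim that, along $\Gamma$,
\begin{equation}\label{lineint}
\begin{split}
\int G(\zeta)(1-\xi^2)\,dt
&=\int_{\vartheta(0)}^{\vartheta(\ell)}g(\vartheta)\,d\vartheta
+O(b\|G\|_{C^1}),\\
\int G(\zeta)\,d\xi
&=\int_{\vartheta(0)}^{\vartheta(\ell)}g(\vartheta)\cos\vartheta\,d\vartheta
+O(b\|G\|_{C^1}).
\end{split}
\end{equation}
Indeed, $v$ and $\xi-\sin\vartheta$ vanish at the endpoints. After an integration
by parts, the two errors are
\begin{gather*}
\int\big(G(\zeta)-g(\vartheta)\big)\,d\vartheta
+\int v\,d\big(G(\zeta)\eta r^{-2}\big),\\
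\int\big(G(\zeta)-g(\vartheta)\big)\,d\xi
-\int(\xi-\sin\vartheta)\,g'(\vartheta)\,d\vartheta.
\end{gather*}
The claim follows from \eqref{Yv} and the Cauchy--Schwarz inequality.

Along $\bar\Gamma$ we have $\vartheta=\arctan t$, and \eqref{lineint} holds with
no error. The final value of $\zeta$ is the same on the two paths, so
$\vartheta(\ell)-\arctan t_+\in2\pi\mathbb Z$. The integral $\int(1-\xi^2)\,dt$
is also the same, and so \eqref{lineint} with $G=1$ shows that this difference is
$O(b)$. For small $\eps_0$ it must vanish. Thus each left hand side in
\eqref{lineint} differs from its value on $\bar\Gamma$ by $O(b\|G\|_{C^1})$.

\emph{Step 4: Conclusion.} Put $u:=\eta(1-\xi^2)$, which equals $\sigma'(t)$
along $\bar\Gamma$, and consider $\omega:=\e(m+au)\cdot d\Gamma$. Its integral
along $\bar\Gamma$ is $\Len(\bar\Gamma)$. By \eqref{form} and Taylor's formula,
\begin{align*}
\omega&=\big(L(m+au)-auL'(m+au)\big)\,dt+aL'(m+au)\,d\xi\\
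&=L(m)\,dt+aL'(m)\,d\xi
+a^2\big(G_1(\zeta)(1-\xi^2)\,dt+G_2(\zeta)\,d\xi\big),
\end{align*}
where
\[
G_1=-\eta u\int_0^1\lambda L''(m+\lambda au)\,d\lambda,\qquad
G_2=u\int_0^1L''(m+\lambda au)\,d\lambda.
\]
These functions are bounded in $C^1(\mathcal A)$ by an absolute constant. For
small $\eps_0$ we have $|m+au|\le\frac12$. Lemma \ref{defect} iv) and Step 3 then
give
\[
\Len(\Gamma)\ge\int_\Gamma\omega+\frac b8
\ge\Len(\bar\Gamma)-Ca^2b+\frac b8\ge\Len(\bar\Gamma)+\frac b{16}.
\qedhere
\]
\end{proof}

\section{Proof of the minimality criterion}\label{sec4}

Throughout this section $f$ satisfies H1 and H2, and $\bar\Gamma$ is its graph
over $[-1,1]$. By solving the equation in H1 we extend $f$ to a slightly larger
interval, on which still $|f'|<\frac12$. The pair
$\bar z=(f/t,2F/t^2)$ is bounded, and $t\bar z'$ is a polynomial in $\bar z$.
Consequently
\begin{equation}\label{symbol}
|f^{(j+1)}(t)|\le C_j|t|^{-j}\qquad\text{for }t\ne0,\ j\ge0.
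\end{equation}

\subsection{A sequence of competitors}

Suppose that Theorem \ref{criterion} is false. Then for every $N$ there is a path
$\Gamma_N\sim_N\bar\Gamma$, with the same initial point, such that
\begin{equation}\label{competitor}
\Len(\Gamma_N)\le\Len(\bar\Gamma),
\end{equation}
and which is not a reparametrization of $\bar\Gamma$. We parametrize it by
arclength on $[0,\ell]$, and write $\Gamma=(t,x)$ for $\Gamma_N$ and $b$ for its
defect.

From now on constants are independent of $N$, every assertion is meant for $N$
large enough, and $o(\cdot)$ refers to $N\to\infty$. By \eqref{competitor}, each
fixed observable is Lipschitz along $\Gamma$, uniformly in $N$.

Choose an integer $k\ge1$ such that $t^k\Psi(x/t,2y/t^2)$ is a polynomial in
$t,x,y$, and define the observables
\begin{equation}\label{defv}
y:=F(-1)+\int x\,dt,\qquad
v:=\int t^k\Big(dx-\Psi\Big(\frac xt,\frac{2y}{t^2}\Big)dt\Big).
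\end{equation}
Along $\bar\Gamma$ we have $y=F(t)$ and $v=0$.

\begin{lemma}
We have $b>0$ and $b\to0$.
\end{lemma}

\begin{proof}
If $b=0$, then $\Gamma$ is a graph over $[-1,1]$, and $\int v^2\,dt=0$ forces
$v=0$. Thus $(x,y)$ and $(f,F)$ solve the same differential system on $[-1,0)$
and on $(0,1]$, with the same values at $t=\pm1$. They coincide, contrary to the
choice of $\Gamma$.

Given $\kappa>0$, approximate $f'$ in $L^1$ by a continuous function
$m:\R\to[-\frac12,\frac12]$, so that the form $\omega=\e(m(t))\cdot d\Gamma$
satisfies $\int_{\bar\Gamma}\omega\ge\Len(\bar\Gamma)-\kappa$. A polynomial form
has the same integral on $\Gamma_N$ and $\bar\Gamma$ for large $N$. By the
Weierstrass theorem and \eqref{competitor}, it follows that
$\int_{\Gamma_N}\omega\to\int_{\bar\Gamma}\omega$. Lemma \ref{defect} iv) now
gives $\limsup b\le8\kappa$.
\end{proof}

With $n,\mu$ as in H2, fix $\alpha\in(0,1)$ such that
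$(1-\alpha)(1+\mu/n)>1$, and set
\[
\delta:=\frac\alpha{2n+2},\qquad\beta:=b^{1-\delta},\qquad T:=b^{1-\alpha}.
\]
Then $b=o(\beta)$, $\beta=o(T)$, $T=o(1)$, and
\begin{equation}\label{scales}
T^{1+\mu/n}=o(b),\qquad
\beta\,(\beta/T)^{1/(2n)}=b^{1+\delta/(2n)}=o(b).
\end{equation}

The next lemma replaces the global Lipschitz constant in Lemma \ref{defect} iii)
by a local one, at the price of replacing $b$ by $\beta$. This is what removes
the effect of the factor $t^k$ in \eqref{defv}.

\begin{lemma}\label{local}
Let $Y$ be an observable that vanishes identically along $\bar\Gamma$, and let
$M\ge1$. Then, for all $s\in[0,\ell]$,
\[
|Y(s)|\le C\beta\esssup_{|s'-s|\le3\beta}|\dot Y(s')|+b^M.
\]
\end{lemma}

\begin{proof}
Fix $j$ with $\delta(j+1)>M$. Set $Y_0=Y$ and $Y_{i+1}=\int Y_i\,dt$. These
observables vanish along $\bar\Gamma$. Thus, for $i\le j$, along $\Gamma$ the
function $Y_i$ vanishes at both endpoints and $\int Y_i^2\,dt=0$. Since
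$|\dot Y_{i+1}|\le|Y_i|$, Lemma \ref{defect} iii) gives by induction
$|Y_j|\le Cb^{j+1}$.

Let $\phi_0\ge0$ be an even smooth function, supported in $[-1,1]$ and with
integral $1$. Put $\phi(r)=\beta^{-1}\phi_0((r-t(s))/\beta)$. After $j$
integrations by parts along $\Gamma$,
\[
\Big|\int\phi(t)\,Y\,dt\Big|=\Big|\int\phi^{(j)}(t)\,Y_j\,dt\Big|
\le C(b/\beta)^{j+1}=o(b^M).
\]
By Lemma \ref{defect} i), $\phi(t(s'))\ne0$ implies $|s'-s|\le3\beta$. Hence
\[
\Big|\int\phi(t)\,(Y-Y(s))\,dt\Big|
\le C\beta\esssup_{|s'-s|\le3\beta}|\dot Y(s')|.
\]
Lemma \ref{defect} i) also gives $|t(s)|\le1+\frac32b$, and therefore
$\int\phi(t)\,dt=\int_{-1}^1\phi\ge\frac14$. The three estimates prove the lemma.
\end{proof}

\subsection{Straightening the competitor}

We now look at the auxiliary path $(t,v)$, which for $\bar\Gamma$ is a segment of
the $t$-axis. Let $Q(s)$ be its signature relative to the zero function. In other
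words, $Q(s)$ is the signature of $(t,v)|_{[0,s]}$, multiplied on the left by
$\exp(-(t(s)+1)X_0)$. For $w\ne\emptyset$, the coefficient $Q_w$ is an observable
of the original path, and it vanishes along $\bar\Gamma$. Where $t<0$ we put
\[
z=(z_1,z_2):=(x/t,\,2y/t^2).
\]

\begin{lemma}\label{connect}
Fix $J\ge1$ and $\varrho>0$. Suppose that $t(s)\le-T/2$ and $|z(s)|\le\varrho$.
Then there is a path $\pi$ in the $(t,v)$-plane, from $(t(s),0)$ to
$(t(s),v(s))$, whose signature agrees with $Q(s)$ up to order $J$, and whose
length in the coordinates $(t,|t(s)|^{-k}v)$ is at most $C\beta$.
\end{lemma}

\begin{proof}
Let $r=|t(s)|$. Since $\beta=o(r)$, on the interval $|s'-s|\le3J\beta$ the
functions $t,x,y$ oscillate by $o(r)$, $o(r)$ and $o(r^2)$, respectively. Thus
$z$ is bounded there, and \eqref{defv} gives $|\dot v|\le Cr^k$.

Let $\tilde Q$ be the relative signature of the path $(t,r^{-k}v)$. Then
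$\tilde Q_w=r^{-kj}Q_w$, where $j$ is the number of letters $1$ in $w$. On the
above interval, \eqref{relative} yields
\[
\Big|\frac d{ds}\tilde Q_w\Big|\le C\max_{|w'|=|w|-1}|\tilde Q_{w'}|.
\]
Apply Lemma \ref{local} to the observables $Q_w$, $1\le|w|\le J$, with
$M=(k+1)J$. Since $b\le r\le2$, we have $r^{-kj}b^M\le C\beta^J$. By induction on
$|w|$ we get
\[
|\tilde Q_w(s')|\le C\beta^{|w|}\qquad\text{for }|s'-s|\le3(J-|w|)\beta.
\]
Now apply (F2) to $\tilde Q(s)$, and return to the coordinates $(t,v)$. The
endpoint of the resulting path is the stated one because $Q_0=0$ and $Q_1=v$.
\end{proof}

Let $s_*$ be the first time at which $t=-T$. As long as $t<0$, let $R$ be the
signature of $\Gamma$ relative to $f$.

\begin{proposition}\label{tube}
For $1\le|w|\le n$ we have
\[
\int_0^{s_*}R_w^2\,ds\le C\beta^{2|w|+1}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: A controlled system.} Put $I_w:=\int R_w^2\,dt$. Let $Z$ be the
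vector formed by $z$ and by all the $R_w$ and $I_w$ with $1\le|w|\le n$. We have
\begin{equation}\label{control}
\begin{gathered}
dx=\Psi(z)\,dt+t^{-k}\,dv,\\
t\,dz_1=dx-z_1\,dt,\qquad t\,dz_2=2(z_1-z_2)\,dt.
\end{gathered}
\end{equation}
Together with \eqref{relative}, this gives a closed system
\begin{equation}\label{closed}
dZ=A_0(t,Z)\,dt+t^{-k}A_1(t,Z)\,dv,
\end{equation}
which does not depend on $N$ and can be driven by other paths in the
$(t,v)$-plane. The $A_i$ are polynomials in $Z$. By \eqref{symbol}, for bounded
$Z$ they satisfy
\begin{equation}\label{coefficients}
|\partial_t^j\partial_Z^\nu A_i|\le C_{j,\nu}|t|^{-1-j}.
\end{equation}
When \eqref{closed} is driven along the $t$-axis, the solution with initial value
$Z(0)$ is $\bar Z(t)=(\bar z(t),0,0)$.

Let $\varrho=1+\sup|\bar Z|$, and choose $K$ so that $A_0(t,\cdot)$ is
$K/|t|$-Lipschitz on the ball $|Z|\le\varrho$. Since $\beta/T$ is a positive
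power of $b$, we can then fix $J$ such that
\begin{equation}\label{J}
\beta^{-1}T^{-K}(\beta/T)^{J+1}=o(\beta^{2n+1}).
\end{equation}

\emph{Step 2: Corrected states.} Set $s_i=i\beta$ and $t_i=t(s_i)$ for
$0\le i\le i_*$, where $i_*$ is the first index with $s_i\ge s_*$. Then
$i_*\le C/\beta$. By Lemma \ref{defect} i),
\[
-1=t_0<t_1<\dots<t_{i_*}\le-T/2.
\]
If $|Z(s_i)|\le\varrho$, let $\pi_i$ be the path of Lemma \ref{connect} at $s_i$,
with $\pi_0$ constant. Let $\hat Z_i$ be the state obtained from $Z(s_i)$ by
driving \eqref{closed} backwards along $\pi_i$. We prove by induction that these
states are defined, and that
\begin{equation}\label{induction}
d_i:=|\hat Z_i-\bar Z(t_i)|\le C_*\,i\,|t_i|^{-K}(\beta/T)^{J+1}
\end{equation}
with a constant $C_*$ independent of $i$ and $N$. By \eqref{J}, this implies
$d_i\le\beta^{2n+1}$.

For $i=0$ there is nothing to prove. Assume \eqref{induction} for some $i<i_*$.
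Use the coordinates $(t/|t_i|,\,v/|t_i|^{k+1})$, and add the first of them to the
unknowns. By \eqref{coefficients}, the system \eqref{closed} takes the form
considered in Lemma \ref{taylor}, with bounds that are uniform in $i$ and $N$ for
$|Z|<\varrho$ and $t/t_i$ close to $1$.

In these coordinates $\pi_i$ and $(t,v)|_{[s_i,s_{i+1}]}$ have length
$O(\beta/T)$. Hence $Z(s_{i+1})=\bar Z(t_i)+o(1)$, so that $\pi_{i+1}$ exists.
The path
\[
P_i:=\pi_i*(t,v)|_{[s_i,s_{i+1}]}*\pi_{i+1}^{-1}
\]
has length $O(\beta/T)$ as well. It drives $\hat Z_i$ to $\hat Z_{i+1}$, and the
solution stays within $o(1)$ of $\bar Z(t_i)$.

By (F1) and the definition of $Q$, the signature of $P_i$ equals
$\exp((t_{i+1}-t_i)X_0)$ up to order $J$. Lemma \ref{taylor} therefore shows that
$\hat Z_{i+1}$ is within $C_*(\beta/T)^{J+1}$ of the value at $t_{i+1}$ of the
solution of $dZ/dt=A_0(t,Z)$ that starts from $\hat Z_i$ at $t_i$. This defines
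$C_*$. Since $\bar Z$ solves the same equation, Gronwall's inequality gives
\[
d_{i+1}\le(t_i/t_{i+1})^Kd_i+C_*(\beta/T)^{J+1}.
\]
As $|t_{i+1}|\le1$, this proves \eqref{induction} for $i+1$.

\emph{Step 3: Conclusion.} Drive \eqref{closed} along
$\pi_i*(t,v)|_{[s_i,s_{i+1}]}$, starting from $\hat Z_i$. Initially the
components $R_w$ and $I_w$ are bounded by $\beta^{2n+1}$. By \eqref{control}, the
total variations of $t$ and $x$ along this path are at most $C\beta$. Induction
on $|w|$ in \eqref{relative} gives $|R_w|\le C\beta^{|w|}$, and then
$|I_w|\le C\beta^{2|w|+1}$. In particular these bounds hold along $\Gamma$ on
each $[s_i,s_{i+1}]$. By Lemma \ref{defect} ii),
\[
\int_0^{s_*}R_w^2\,ds\le2I_w(s_*)+3b\max_{[0,s_*]}R_w^2\le C\beta^{2|w|+1}.
\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{criterion}}

We cut $\Gamma$ into three arcs and bound the length of each from below.

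\emph{Step 1: The outer arcs.} By Proposition \ref{tube}, there is
$s_-\in[s_*-T,s_*]$ such that
\[
\sum_{1\le|w|\le n}\beta^{-2|w|}R_w(s_-)^2\le C\beta/T.
\]
Put $t_-=t(s_-)\in[-2T,-T]$. By (F2) and \eqref{scales}, up to order $n$ the
series $R(s_-)$ is the signature of a path $\lambda_-$ of length $o(b)$. This
means that
\begin{equation}\label{left}
\Gamma|_{[0,s_-]}\sim_n\bar\Gamma|_{[-1,t_-]}*\lambda_-.
\end{equation}
Here and below, paths are translated as needed before concatenation.

We have $R_1=x-f(t)$. Formula \eqref{form} gives
\[
\int_0^{s_-}\e(f'(t))\cdot d\Gamma
=\Len(\bar\Gamma|_{[-1,t_-]})+\int_0^{s_-}L'(f'(t))\,dR_1.
\]
By Lemma \ref{defect} ii), $\int_0^{s_-}t^{-2}\,ds\le C/T$. We integrate by parts
and use \eqref{symbol}, Proposition \ref{tube} and \eqref{scales}, to find
\[
\Big|\int_0^{s_-}L'(f'(t))\,dR_1\Big|
\le|R_1(s_-)|+C\int_0^{s_-}\frac{|R_1|}{|t|}\,ds
\le C\beta\,(\beta/T)^{1/2}=o(b).
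\]
Hence, by Lemma \ref{defect} iv),
\begin{equation}\label{leftlength}
\Len(\Gamma|_{[0,s_-]})\ge\Len(\bar\Gamma|_{[-1,t_-]})
+\tfrac18\,b(\Gamma|_{[0,s_-]})-o(b).
\end{equation}

Now replace $\Gamma(s)$ by $-\Gamma(\ell-s)$ and $f(t)$ by $-f(-t)$. This
preserves lengths, defects, the relations $\sim_N$ and the hypotheses. The same
argument provides a time $s_+$, with $t_+=t(s_+)\in[T,2T]$, and a path
$\lambda_+$ of length $o(b)$, such that
\begin{gather}
\Gamma|_{[s_+,\ell]}\sim_n\lambda_+*\bar\Gamma|_{[t_+,1]},\label{right}\\
\Len(\Gamma|_{[s_+,\ell]})\ge\Len(\bar\Gamma|_{[t_+,1]})
+\tfrac18\,b(\Gamma|_{[s_+,\ell]})-o(b).\label{rightlength}
\end{gather}
By Lemma \ref{defect} i), $s_-<s_+$.

\emph{Step 2: The inner arc.} Since $\Gamma\sim_n\bar\Gamma$, cancellation in the
group $\F_n$ together with \eqref{left} and \eqref{right} gives
\[
\lambda_-*\Gamma|_{[s_-,s_+]}*\lambda_+\sim_n\bar\Gamma|_{[t_-,t_+]}.
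\]
Let $\Gamma'$ be the graph over $[t_-,t_+]$ of the function $\varphi_{2T}$ from
H2. Let $g$ and $g'$ be the signatures of $\bar\Gamma|_{[t_-,t_+]}$ and
$\Gamma'$. Both paths have length $O(T)$, and their velocities differ by
$O(T^{1+\mu})$ in $L^1$. By multilinearity, $|g'_w-g_w|\le CT^{|w|+\mu}$ for
$1\le|w|\le n$. The same bound follows for the corresponding coefficients of
$g^{-1}g'=1+g^{-1}(g'-g)$.

By (F2) and \eqref{scales} there is thus a path $\lambda$, of length at most
$CT^{1+\mu/n}=o(b)$, with
\[
\lambda_-*\Gamma|_{[s_-,s_+]}*\lambda_+*\lambda\sim_n\Gamma'.
\]
The lengths of $\Gamma'$ and $\bar\Gamma|_{[t_-,t_+]}$ differ by
$O(T^{1+\mu})=o(b)$. Since $\varphi_{2T}$ is stable of order $n$,
\begin{equation}\label{innerlength}
\Len(\Gamma|_{[s_-,s_+]})\ge\Len(\bar\Gamma|_{[t_-,t_+]})
+\tfrac1{16}\,b(\Gamma|_{[s_-,s_+]})-o(b).
\end{equation}

The sum of \eqref{leftlength}, \eqref{rightlength} and \eqref{innerlength} yields
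\[
\Len(\Gamma)\ge\Len(\bar\Gamma)+\tfrac1{16}\,b-o(b).
\]
As $b>0$, this contradicts \eqref{competitor} for large $N$. Theorem
\ref{criterion} is proved. \qed

\section{Proof of the main theorem}\label{sec5}

\subsection{An attracting cycle}

Denote by $P(p,q)$ the right hand side of the first equation in \eqref{system},
and set
\[
B_\pm:=1-pq\mp3(q-p)=1-p^2\mp(3\pm p)(q-p).
\]
Consider the bounded region
\[
\mathcal D:=\{(p,q):\ |p|<1,\ B_+>0,\ B_->0\}.
\]

\begin{lemma}\label{cycle}
The sets $\mathcal D$ and $\partial\mathcal D$ are invariant under the flow of
\eqref{system}. Moreover:
\begin{itemize}
\item[\emph{i)}] If $(p^*,q^*)$ is a solution lying in $\partial\mathcal D$, then
$t\,p^*(-\log|t|)$ is one of the functions
\[
\pm t,\qquad\pm\big(2\rho\,\sigma(t/\rho)-t\big)\quad(\rho>0).
\]
\item[\emph{ii)}] The solution with $p(0)=q(0)=\frac12$ lies in $\mathcal D$. For
$\tau\ge0$ its distance from $\partial\mathcal D$ is at most
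$Ce^{-\kappa\tau}$, for some $C,\kappa>0$.
\item[\emph{iii)}] For this solution, $\liminf p(\tau)=-1$ and
$\limsup p(\tau)=1$ as $\tau\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Along any solution, $\dot B_+=(3-q)\dot p-(3+p)\dot q$. Substituting
\eqref{system} and factoring, we obtain the first of the identities
\begin{equation}\label{cofactor}
\dot B_+=\tfrac14(3-p)(p+q)\,B_+,\qquad\dot B_-=-\tfrac14(3+p)(p+q)\,B_-.
\end{equation}
The second follows from the symmetry $(p,q)\mapsto(-p,-q)$ of the system.

The boundary of $\mathcal D$ consists of the equilibria $\pm(1,1)$ and of the two
arcs $\{B_\pm=0,\ |p|<1\}$. On the arc $B_+=0$ we have $q-p=(1-p^2)/(3+p)$, and
so
\[
\dot p=\tfrac14(1-p^2)(3+p).
\]
Thus $c=(1+p)/2$ solves $\dot c=c(1-c^2)$, that is,
$c(\tau)=(1+e^{-2\tau}/\rho^2)^{-1/2}$ for some $\rho>0$. This arc is therefore a
complete orbit from $(-1,-1)$ to $(1,1)$, on which
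$t\,p(-\log|t|)=2\rho\,\sigma(t/\rho)-t$. The other arc is its symmetric image.
This proves i) and the invariance of both sets.

Next, put $E:=B_+B_-e^{-q^2/8}$. From \eqref{cofactor},
\[
\dot E=\big(-\tfrac12p(p+q)-\tfrac12q(q-p)\big)E=-\tfrac12(p^2+q^2)\,E.
\]
The point $(\frac12,\frac12)$ belongs to $\mathcal D$, and there $0<E<1$. Since
$E$ decreases along the solution and equals $1$ at the origin, the solution stays
away from the origin. Hence $E\le e^{-2\kappa\tau}$ for some $\kappa>0$, and
$\min\{B_+,B_-\}\le Ce^{-\kappa\tau}$. As $|\partial_qB_\pm|\ge2$ for $|p|\le1$,
we get ii).

Finally, by ii) the $\omega$-limit set of the solution is a compact invariant
subset of $\partial\mathcal D$. If it did not contain $(-1,-1)$, it could not
meet either arc, and the solution would converge to $(1,1)$. By \eqref{cofactor}
we would then have $\dot B_+/B_+\to1$. This is impossible, because $B_+$ is
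positive and bounded. In the same way the $\omega$-limit set contains $(1,1)$,
which proves iii).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
We check the hypotheses of Theorem \ref{criterion} for $f=f_\eps$. Write
$\tau=-\log|t|$.

\emph{Step 1: The differential equation.} We have $f'=\eps\,(p-P(p,q))$. Since
$\mathcal D$ is bounded, the Lipschitz constant of $f$ is less than $\frac12$ for
small $\eps$. The second equation in \eqref{system} gives
$\frac d{dt}(t^2q/2)=tp$, so that $2F/t^2=\eps q$. Also $f/t=\eps p$. Hence H1
holds with
\[
\Psi(z_1,z_2)=z_1-\eps P(z_1/\eps,z_2/\eps).
\]

\emph{Step 2: Approximation by one layer.} Let $T\in(0,1]$ and $\tau_0=-\log T$.
By Lemma \ref{cycle} ii), there is a solution $(p^*,q^*)$ in $\partial\mathcal D$
whose distance from $(p,q)$ at time $\tau_0$ is at most $CT^\kappa$. Let $K\ge1$
be a Lipschitz constant for the vector field \eqref{system} on
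$\overline{\mathcal D}$, and put $\mu=\kappa/(2K)$. Both solutions are bounded,
so Gronwall's inequality gives, for $\tau\ge\tau_0$,
\[
|(p,q)(\tau)-(p^*,q^*)(\tau)|\le C\min\{1,T^\kappa e^{K(\tau-\tau_0)}\}
\le CT^\mu e^{(\tau-\tau_0)/2}.
\]
Set $\varphi_T(t):=\eps\,t\,p^*(-\log|t|)$. If $2\eps\le\eps_0$, this function is
stable of order $17$, by Lemma \ref{cycle} i), Theorem \ref{layer} and rescaling.
Moreover $\varphi_T'=\eps\,(p^*-P(p^*,q^*))$, and therefore
\[
\int_{-T}^T|f'-\varphi_T'|\,dt\le CT^\mu\int_{-T}^T(T/|t|)^{1/2}\,dt
\le CT^{1+\mu}.
\]
This is H2. Assertion i) now follows from Theorem \ref{criterion}.

\emph{Step 3: Behavior at the origin.} The limits in ii) are given by Lemma
\ref{cycle} iii). Along the arclength parametrization of the graph we have
$\dot t\ge\frac12$. If $\gamma$ had a one-sided derivative at $0$, so would its
projection to the plane, and $f(t)/t$ would converge from that side. This proves
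ii).

Suppose now that $\tau_j\to\infty$ and that $(p,q)(\tau_j)$ converges. Then
$(p,q)(\tau_j+\cdot)$ converges locally uniformly on $\R$ to a solution
$(p^*,q^*)$ in $\partial\mathcal D$. With $r_j=e^{-\tau_j}$, the functions
$f(r_jt)/r_j$ converge to $\eps\,t\,p^*(-\log|t|)$. Their derivatives are bounded
and converge at every $t\ne0$. Hence their arclength functions and their iterated
integrals converge locally uniformly, and the lift of the limit graph is a
blow-up of $\gamma$.

By Lemma \ref{cycle} iii) we can choose $\tau_j$ so that $p(\tau_j)$ tends to
$1$, to $-1$, or to $0$. By Lemma \ref{cycle} i), the first two choices give the
lines of slopes $\eps$ and $-\eps$. The third gives a layer
$\pm\eps(2\rho\,\sigma(t/\rho)-t)$, which is not a line. This proves iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Both functions have Lipschitz constant less than $\frac12$. They satisfy H1 with
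$\Psi(z_1,z_2)=(1+\mu)z_1$, and H2 with $n=1$ and $\varphi_T=0$. Theorem
\ref{criterion} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} A. Agrachev, \emph{Some open problems}, in: Geometric control theory
and sub-Riemannian geometry, Springer INdAM Ser. 5, Springer, 2014.

\bibitem{BCJPS} D. Barilari, Y. Chitour, F. Jean, D. Prandi, M. Sigalotti,
\emph{On the regularity of abnormal minimizers for rank 2 sub-Riemannian
structures}, J. Math. Pures Appl. 133 (2020).

\bibitem{BFPR} A. Belotto da Silva, A. Figalli, A. Parusi\'nski, L. Rifford,
\emph{Strong Sard conjecture and regularity of singular minimizing geodesics for
analytic sub-Riemannian structures in dimension 3}, Invent. Math. 229 (2022).

\bibitem{BM} A. Bravo-Doddoli, R. Montgomery, \emph{Geodesics in jet space},
Regul. Chaotic Dyn. 27 (2022).

\bibitem{CJ} Y. Chitour, F. Jean, R. Monti, L. Rifford, L. Sacchelli,
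M. Sigalotti, A. Socionovo, \emph{Not all sub-Riemannian minimizing geodesics are
smooth}, arXiv:2501.18920.

\bibitem{CFG} E. Cinti, B. Franchi, M. d. M. Gonz\'alez,
\emph{$\Gamma$-convergence of variational functionals with boundary terms in
Stein manifolds}, arXiv:1612.07533.

\bibitem{FV} P. Friz, N. Victoir, \emph{Multidimensional stochastic processes as
rough paths}, Cambridge University Press, 2010.

\bibitem{H} E. Hakavuori, \emph{ODE trajectories as abnormal curves in Carnot
groups}, J. Differential Equations 300 (2021).

\bibitem{HL1} E. Hakavuori, E. Le Donne, \emph{Non-minimality of corners in
subriemannian geometry}, Invent. Math. 206 (2016).

\bibitem{HL2} E. Hakavuori, E. Le Donne, \emph{Blowups and blowdowns of geodesics
in Carnot groups}, J. Differential Geom. 123 (2023).

\bibitem{LPS} E. Le Donne, N. Paddeu, A. Socionovo, \emph{Metabelian
distributions and sub-Riemannian geodesics}, preprint, 2024.

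\bibitem{LM} G. P. Leonardi, R. Monti, \emph{End-point equations and regularity
of sub-Riemannian geodesics}, Geom. Funct. Anal. 18 (2008).

\bibitem{LS} W. Liu, H. J. Sussmann, \emph{Shortest paths for sub-Riemannian
metrics on rank-two distributions}, Mem. Amer. Math. Soc. 118 (1995), no. 564.

\bibitem{MM} L. Modica, S. Mortola, \emph{Un esempio di $\Gamma^-$-convergenza},
Boll. Un. Mat. Ital. B (5) 14 (1977).

\bibitem{Mo1} R. Montgomery, \emph{Abnormal minimizers}, SIAM J. Control Optim.
32 (1994).

\bibitem{Mo2} R. Montgomery, \emph{A tour of subriemannian geometries, their
geodesics and applications}, American Mathematical Society, 2002.

\bibitem{Monti} R. Monti, \emph{The regularity problem for sub-Riemannian
geodesics}, in: Geometric control theory and sub-Riemannian geometry, Springer
INdAM Ser. 5, Springer, 2014.

\bibitem{MPV} R. Monti, A. Pigati, D. Vittone, \emph{Existence of tangent lines
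to Carnot--Carath\'eodory geodesics}, Calc. Var. Partial Differential Equations
57 (2018).

\bibitem{RSS} T. Rossi, A. J. A. Schiavoni Piazza, A. Socionovo, \emph{Interior
singularity and branching of geodesics in real-analytic sub-Riemannian
manifolds}, preprint, 2026.

\bibitem{Ta} F. Takens, \emph{Heteroclinic attractors: time averages and moduli
of topological conjugacy}, Bol. Soc. Brasil. Mat. 25 (1994).

\end{thebibliography}

\end{document}
```

Typographical correction: in item (F1) of Section 2.1, `$\G\Gamma$` should read `$\Gamma$`.
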